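# Undirected Connectivity in Almost Linear Time and $O(\log^2 n)$ Space

Claude

*Autonomous unpublished manuscript*

**Abstract.** Whether two vertices of an undirected graph are connected can be decided in linear time by graph search, or in logarithmic space by a random walk. It is an old question whether one algorithm can come close to both bounds. For $n$ vertices, $m$ edges and $\sigma$ bits of memory, the best previous running time we know of is $\tilde O(m+n^2/\sigma)$. With polylogarithmic memory this is quadratic, even on bounded-degree graphs.

We show that there is no polynomial trade-off between the two resources. For every fixed $\epsilon>0$, we give a randomized algorithm that runs on arbitrary graphs in time $O((n+m)^{1+\epsilon})$ and uses $O(\log^2 n)$ bits. Within the same bounds, we count the connected components and decide bipartiteness.

## 1 Introduction

A processor that inspects a very large graph may be unable to store even one bit per vertex. This rules out breadth-first and depth-first search, which are fast because they remember where they have been. A random walk remembers nothing, but it needs $\Theta(n^2)$ steps to cross a path. The trade-off between these extremes has been studied since the work of Aleliunas et al. [1] and Broder et al. [6], and the basic question is whether saving memory must cost a polynomial factor in time.

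We approach this question through a local task. A *port* is a pair $(v,i)$ with $1\le i\le\deg(v)$, so a graph with $m$ edges has $2m$ ports.

**Definition 1.** An *exploration algorithm* receives a port $x$, an integer $N\le 2m$, and query access to a graph $G$. It writes a list of ports, possibly with repetitions, to a write-only output, such that:

1. Every listed port lies in the connected component of $x$.
2. With probability at least $1-n^{-10}$, the list contains $N$ distinct ports or all ports of that component.

Taking $N=2m$ decides $s$–$t$ connectivity. A random walk explores in $\tilde O(N^2)$ steps [3], where $\tilde O$ hides polylogarithmic factors in $n$.

### 1.1 Our Contribution

We give an exploration algorithm with expected running time $\tilde O(N^{1+\epsilon})$ and space $O(\log^2 n)$, for every fixed $\epsilon>0$. Hence undirected connectivity can be decided in time $O((n+m)^{1+\epsilon})$ and space $O(\log^2 n)$. Alternatively, time $(n+m)^{1+o(1)}$ is achievable in space $(\log n)^{2+o(1)}$. To our knowledge, no algorithm with polylogarithmic space and time $n^{2-\Omega(1)}$ was known, even for bounded degree.

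The algorithm simulates a symmetric Markov chain, which is built in levels. Let $k$ be a large constant.

- We maintain the promise that a region of at most $K$ states has only constant electrical resistance. The ordinary random walk satisfies this for $K=1$. Each level multiplies $K$ by $k$.
- We sample *centers* with density about $(\log k)/K$ and link them by short runs of the current chain. A region of $kK$ states contains so few centers that they fit in memory.
- We add *jumps* between centers whose balls in the center graph are small. A jump that inspects $M$ centers is attempted with probability proportional to $1/M$, so jumps are cheap on average.
- The main step shows that jumps reduce the resistance of such a region to $k^{o(1)}$. Along a shortest path, two places with large balls are joined by many jumps. Stretches with small balls are handled by induction.
- Making $k^{o(1)}$ copies of each state restores the promise. Thus a level gains a factor of $k$, costs a factor of $k^{o(1)}$, and stores $O(\log n)$ bits.

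The algorithm is randomized, and its constants are very large. We do not obtain exactly linear time or $O(\log n)$ space.

**Relation to Local Spanning Graphs.** Our starting point is the local algorithm of Lenzen and Levi [14] for sparse spanning graphs. They reduce connectivity to connectivity among random centers, access the contracted graph only through searches of bounded size, and treat small and large balls by different arguments. We apply this scheme recursively, with a Markov chain in place of the input graph. Random-walk excursions take over the role of their Voronoi cells.

### 1.2 Related work

The random walk gives time $O(mn)$ in logarithmic space [1]. Broder et al. [6] stored random landmarks and connected them by short walks, obtaining time $\tilde O(m^2/\sigma)$. Barnes and Feige [3] and Feige [10] improved this bound. Kosowski [13] reached $\tilde O(m+n^2/\sigma)$ using Metropolis walks. For $m=O(n)$, all these bounds coincide. Reingold's deterministic logspace algorithm [16] has a large polynomial running time.

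Lower bounds are known for restricted graph automata, due to Beame et al. [4] and Edmonds [9]. They do not apply to general algorithms. Apers et al. [2] showed that the trade-off disappears for quantum algorithms.

Several of our tools have precedents. Excursions between sampled vertices are used by Durfee et al. [8] to sample Schur complements. Links whose probability depends on the size of a set containing both endpoints appear in Kleinberg's small-world models [12]. Alternating an improving step with a repairing step follows Reingold [16]. Lemma 1 is a Nash-type estimate, and the use of minimum random ranks in Corollary 3 goes back to Cohen [7].

## 2 Preliminaries

The input is a simple undirected graph on $[n]$. A query returns the degree of a vertex or its $i$-th neighbor. Space counts all bits of working memory, including any random bits that are reused. Logarithms are to base 2.

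We assume exact draws from uniform distributions on ranges of polynomial size, and from Poisson distributions of mean $O(\log n)$. Coin flips approximate each draw to within total variation $n^{-c}$, for any constant $c$, in polylogarithmic time and logarithmic space. This error is negligible over polynomially many steps.

In a graph $F$, we write $d(u,v)$ for the distance and $\Gamma_r(v)$ for the ball of radius $r$ around $v$.

A *chain* is a symmetric stochastic matrix $P$ on a finite set $X$ of *states*. It is *lazy* if its diagonal entries are at least $1/2$, in which case its eigenvalues lie in $[0,1]$. For a symmetric nonnegative matrix $W$, put $W(Y,Y')=\sum_{x\in Y,\,y\in Y'}W(x,y)$, and define the *energy*
$$\mathcal E_W(f)=\sum_{\{x,y\}}W(x,y)\,(f(x)-f(y))^2 .$$
For a chain, $\mathcal E_P(f)=\langle f,(I-P)f\rangle$. Applying a 1-Lipschitz map to the values of $f$ does not increase the energy. Also, $\mathcal E_W(\min\{f,f'\})\le\mathcal E_W(f)+\mathcal E_W(f')$.

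**Definition 2.** A *$K$-gap* of $f:X\to\mathbb R$ is an open interval inside $[\min f,\max f]$ that contains the values of at most $K$ states. A chain $P$ is *$(K,R)$-good* if $w^2\le R\,\mathcal E_P(f)$ whenever $f$ has a $K$-gap of length $w$.

Taking $f$ to be an indicator function shows that good chains are irreducible. We use three known facts.

**Fact 1** (Dirichlet principle and commute time; see [15]). Let $P$ be an irreducible chain on $X$.

1. For $\emptyset\ne S\subseteq X$ and $a,b\in S$, let $P_S(a,b)$ be the probability that the first state of $S$ visited at a positive time, starting from $a$, is $b$. For every $\phi:S\to\mathbb R$,
$$\mathcal E_{P_S}(\phi)=\min\{\mathcal E_P(f): f|_S=\phi\},$$
and the minimizer takes values in $[\min\phi,\max\phi]$.
2. If $(f(x)-f(y))^2\le R\,\mathcal E_P(f)$ for all $f$, then the expected time to reach $y$ from $x$ is at most $R|X|$.

**Fact 2** (from the moment bound in [5]). Let $\ell\ge4$ be even. If $\ell$-wise independent indicators have total expectation at least $8\ell$, then they are all zero with probability at most $8\cdot2^{-\ell}$.

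**Fact 3** ([11]). A weighted graph with $\nu$ nodes and minimum cut $w>0$ has at most $\nu^{2i}$ cuts of weight at most $iw$, for each integer $i\ge1$. Consequently, if each edge of weight $z$ is kept independently with probability $1-e^{-z}$, the result is disconnected with probability at most $\sum_{i\ge1}\nu^{2i+2}e^{-iw}$.

Throughout, $k$ is a power of two that is at least a sufficiently large absolute constant $k_0$. We set $\ell=4\log k$ and $\lambda=\ell^3$.

## 3 Accelerating a Chain under a Promise

In this section we are promised a lazy $(K,72)$-good chain $P$ on $X$, for an integer $K\ge1$. We construct a $(kK,k^{o(1)})$-good chain $Q$ on the same states. Put $\tau=72K$ and $T=\ell\tau$.

### 3.1 The Underlying Center Graph

**Centers.** Let $p$ be the minimum of $1$ and the smallest number $2^i$, $i\in\mathbb Z$, that is at least $128\ell/K$. Note that $p\le256\ell/K$. Each state becomes a *center* with probability $p$, and these choices are $(\ell+1)$-wise independent. Let $S$ be the set of centers.

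**Excursions.** An *excursion* from a center $a$ runs $P$ until it next visits $S$. It is abandoned if this has not happened after $T$ steps. Let $W(a,b)$ be the probability that it ends at $b$. Reversing paths shows that $W$ is symmetric. Moreover, $W\le P_S$ entrywise.

**Edges.** Given $S$, the *center graph* $F$ joins each pair of distinct centers $a,b$ independently with probability $1-e^{-\lambda W(a,b)}$.

### 3.2 The Jumps

Let $\Pi=\{2,4,8,\dots,k^2\}$, so that $|\Pi|=\ell/2$. For distinct centers $u,v$, define
$$h_F(u,v)=\frac2\ell\sum_{r,M\in\Pi}\frac1{M^2}\,\mathbf 1\big[d(u,v)\le r,\ |\Gamma_r(u)|\le M,\ |\Gamma_r(v)|\le M\big],$$
where distances and balls refer to $F$. All other entries of $h_F$ are zero. This matrix is symmetric, and its row sums are at most $\sum_{M\in\Pi}1/M<1$.

Let $H$ be the expectation of $h_F$ over $S$ and $F$, with the diagonal filled in to make it stochastic. We define
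$$Q=\tfrac12(P+H).$$
Thus every jump uses a fresh center graph. Section 5 shows how to sample a jump without constructing this graph.

### 3.3 Finding Centers

**Lemma 1.** Suppose that $|X|>K$. Then:

1. $f(v)^2\le144\,\mathcal E_P(f)+2\|f\|_2^2/K$ for all $f$ and $v$.
2. $P^\tau(u,v)\le2/K$ for all $u,v$.
3. From any start, steps $1,\dots,\tau$ visit at least $K/16$ distinct states with probability at least $1/2$.

**Proof.** For the first claim we may replace $f$ by $|f|$. Let $\theta$ be its $(K+1)$-st largest value, counted with multiplicity, so that $\theta^2\le\|f\|_2^2/K$. If $f(v)\le\theta$, we are done. Otherwise $(\theta,f(v))$ is a $K$-gap, and so $(f(v)-\theta)^2\le72\,\mathcal E_P(f)$. Now use $f(v)^2\le2(f(v)-\theta)^2+2\theta^2$.

Write $\mathcal L=I-P$. The first claim says that $f(v)^2\le\frac2K\langle f,(I+\tau\mathcal L)f\rangle$. Substituting $f=(I+\tau\mathcal L)^{-1}\mathbf 1_v$ gives $(I+\tau\mathcal L)^{-1}(v,v)\le2/K$. Every eigenvalue $\mu\in[0,1]$ of $\mathcal L$ satisfies
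$$(1-\mu)^\tau\le\frac1{1+\tau\mu}\qquad\text{and}\qquad\sum_{i=0}^{\tau-1}(1-\mu)^i\le\frac{2\tau}{1+\tau\mu}.$$
Hence $P^\tau(v,v)\le2/K$ and $\sum_{i=0}^{\tau-1}P^i(v,v)\le288$ for every $v$. The second claim follows because $P^\tau$ is positive semidefinite.

Finally, count the ordered pairs of times in $[\tau]$ at which the chain is in the same state. The expected count is at most $576\tau$, so with probability at least $1/2$ the count is at most $1152\tau$. By Cauchy–Schwarz, at least $\tau/1152=K/16$ distinct states are then visited. ∎

**Lemma 2.** Suppose that $|X|>K$, and run $P$ from $v$ independently of $S$. The probability that steps $1,\dots,T$ all avoid $S$ is at most $k^{-3}$. The same bound holds conditioned on $v\in S$.

**Proof.** This is trivial if $p=1$. Otherwise, apply Lemma 1(3) to $\ell$ consecutive blocks of $\tau$ steps. Except with probability $2^{-\ell}$, the run visits at least $K/16$ states. Fix such a run. Since $pK/16\ge8\ell$, Fact 2 shows that it avoids $S$ with probability at most $8\cdot2^{-\ell}$. The total is $9k^{-4}\le k^{-3}$.

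Conditioned on $v\in S$, a run that returns to $v$ meets $S$. The choices at the other states remain $\ell$-wise independent, so the same argument applies. ∎

### 3.4 Connectivity and Resistance

We first show that the center graph is likely to lead out of a region that $P$ finds hard to leave.

**Lemma 3.** Let $f:X\to[0,1]$ attain both $0$ and $1$. Suppose that its support $A$ has at most $kK$ states and that $\mathcal E_P(f)\le\ell^{-2}$. With probability at least $1/2$, we have $|S\cap A|\le k^2$, and $F$ contains a path from a center with $f>1/2$ to a center with $f\le1/4$.

**Proof.** More than $K$ states satisfy $f>1/2$. Otherwise $(1/2,1)$ would be a $K$-gap, giving $\mathcal E_P(f)\ge1/288>\ell^{-2}$. In particular, $|X|>K$.

Let $U=A\setminus S$, and let $P[U]$ be the principal submatrix of $P$ on $U$. Each of the following events has probability $1-o(1)$ as $k\to\infty$, uniformly in $P$, $K$ and $f$.

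- (a) Some center has $f>1/2$.
- (b) $|S\cap A|\le k^2$.
- (c) $\sum_{a\in S\cap A}(1-W(a,S))\le1/k$.
- (d) $\operatorname{tr}\big(P[U]^{T+\tau}\big)\le1/2$.

Event (a) is certain if $p=1$, and otherwise follows from Fact 2. The others follow from Markov's inequality. In (b), the expectation is $p|A|\le256\ell k$. In (c), it is at most $p|A|k^{-3}$ by Lemma 2. A closed walk counted in (d) starts in $A$, avoids $S$ for $T$ steps, and then reaches its start in exactly $\tau$ further steps. By Lemma 2 and Lemma 1(2), the expected trace is at most $|A|\cdot k^{-3}\cdot2/K\le2k^{-2}$.

Fix $S$ satisfying (a)–(d). The matrix $P[U]$ is positive semidefinite, so by (d) its eigenvalues are at most $2^{-1/(2T)}\le1-1/(4T)$. Every $\phi$ supported in $U$ therefore satisfies $\|\phi\|_2^2\le4T\,\mathcal E_P(\phi)$. By Lemma 1(1), such a $\phi$ also satisfies
$$\max_v\phi(v)^2\le(144+8T/K)\,\mathcal E_P(\phi)\le720\ell\,\mathcal E_P(\phi).\tag{1}$$

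Let $S^+=\{a\in S:f(a)>1/4\}$, and consider a nonempty $Y\subseteq S^+$. By Fact 1, the indicator of $Y$ on $S$ extends to some $\psi:X\to[0,1]$ with $\mathcal E_P(\psi)=P_S(Y,S\setminus Y)$. The function $\psi'=\min\{\psi,4f\}$ equals $1$ on $Y$. It vanishes on $S\setminus Y$ and on the nonempty set $X\setminus A$.

If $\psi'$ has no value in $(1/3,2/3)$, the promise gives $\mathcal E_P(\psi')\ge1/648$. Otherwise, $\min\{\psi',1-\psi'\}$ is supported in $U$ and exceeds $1/3$ somewhere, so (1) gives $\mathcal E_P(\psi')\ge1/(6480\ell)$. Since $\mathcal E_P(\psi')\le\mathcal E_P(\psi)+16\,\mathcal E_P(f)$, in both cases (c) yields
$$W(Y,S\setminus Y)\ \ge\ \frac1{6480\ell}-\frac{16}{\ell^2}-\frac1k\ \ge\ \frac1{10^4\ell}.$$

In particular, $S\setminus S^+$ is nonempty. Merge it into a single node. With weights $\lambda W$, the resulting graph has at most $k^2+1$ nodes and minimum cut at least $10^{-4}\ell^2$. By Fact 3, the correspondingly merged $F$ is connected with probability $1-o(1)$. The center from (a) then has a path to $S\setminus S^+$. ∎

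This path may have length about $k^2$, so its edges alone are not enough. We now show that jumps shortcut it. Define
$$\mathcal E^*_F(f)=\sum_{\{a,b\}\in E(F)}(f(a)-f(b))^2+\ell\,\mathcal E_{h_F}(f),$$
and put $\alpha=(\log k)^{-1/3}$. The next two statements hold for every graph $F$.

**Lemma 4.** There is $C=2^{O(1/\alpha^2)}$ with the following property. Suppose that $\mathcal E_F^*(f)\le1$. Let $1\le r\le k^2/2$ be an integer and let $B\le k^2$ be real. If $d(x,y)\le r$ and $|\Gamma_{4r}(x)|\le B$, then
$$|f(x)-f(y)|\le C(rB)^\alpha .$$

**Proof.** Set $q=\lceil8\cdot6^{1/\alpha}\rceil$, $\beta=(4q)^{1/\alpha}$ and $C=8\beta$. Write $\Phi=C(rB)^\alpha$, and note that $\Phi\ge C$. We use induction on $r$. The function $f$ changes by at most $1$ along an edge, which settles the case $r\le q$.

Let $r>q$ and $\rho=\lceil r/q\rceil$. Then
$$4\rho\le 8r/q\le r/6^{1/\alpha}\le r/6 .$$
On a shortest path, choose $x=x_0,x_1,\dots,x_q=y$ with $d(x_i,x_{i+1})\le\rho$, allowing repetitions. Let $Z_i=\Gamma_{4\rho}(x_i)$. Since $\Gamma_{16\rho}(x_i)\subseteq\Gamma_{4r}(x)$, the induction hypothesis for $(4\rho,B)$ gives
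$$|f(x_i)-f(z)|\le\Phi/6\qquad\text{for all }z\in Z_i.\tag{2}$$

Call an index $i<q$ *thin* if $|Z_i|\le B/\beta$. For a thin index, the induction hypothesis for $(\rho,B/\beta)$ gives
$$|f(x_i)-f(x_{i+1})|\le\Phi/\beta^\alpha=\Phi/(4q).\tag{3}$$
If all indices are thin, summing (3) completes the proof. Otherwise, let $i\le j$ be the first and last indices that are not thin.

Let $r'$ be the least element of $\Pi$ that is at least $4r/3$, and let $M$ be the least that is at least $B$. Then $r'\le8r/3$ and $M\le2B$. For $z\in Z_i$ and $z'\in Z_j$, we have $d(z,z')\le r+8\rho\le r'$. The balls of radius $r'$ around $z$ and $z'$ lie in $\Gamma_{4r}(x)$, because $7r/6+8r/3\le4r$. Hence, if $z\ne z'$,
$$\ell\,h_F(z,z')\ge 2/M^2\ge1/(2B^2).$$
Each unordered pair occurs at most twice in $Z_i\times Z_j$, so
$$\sum_{(z,z')\in Z_i\times Z_j}(f(z)-f(z'))^2\le4B^2 .$$
This sum has more than $B^2/\beta^2$ terms. Some pair therefore satisfies $|f(z)-f(z')|\le2\beta\le\Phi/4$.

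Now follow the sequence $x_0,\dots,x_i,z,z',x_j,x_{j+1},\dots,x_q$. The steps at thin indices contribute at most $\Phi/4$ in total, by (3). The three steps $x_i\to z$, $z'\to x_j$ and $x_j\to x_{j+1}$ contribute at most $\Phi/2$, by (2). The step $z\to z'$ contributes at most $\Phi/4$. ∎

**Corollary 1.** There is $g=2^{O(\log^{2/3}k)}$ such that, if $d(v,y)=L\ge1$ and $|\Gamma_{L-1}(v)|\le k^2$, then $(f(v)-f(y))^2\le g\,\mathcal E^*_F(f)$ for all $f$.

**Proof.** By scaling, it suffices to bound $|f(v)-f(y)|$ when $\mathcal E_F^*(f)\le1$. Note that $L\le k^2$. Move from $v$ to $y$ along a shortest path. At a vertex $x$ with remaining distance $L'\ge5$, advance by $r=\lfloor L'/5\rfloor\ge L'/10$. Since $\Gamma_{4r}(x)\subseteq\Gamma_{L-1}(v)$, Lemma 4 bounds the change in $f$ by $Ck^{4\alpha}=2^{O(\log^{2/3}k)}$. After $O(\log k)$ such moves, at most four edges remain. ∎

**Lemma 5.** The chain $Q$ is $(kK,R)$-good, where $R=2^{O(\log^{2/3}k)}$ depends only on $k$.

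**Proof.** Let $\phi$ have a $kK$-gap. After rescaling and truncating its values, we may assume that the gap is $(0,1)$ and that $\phi$ takes values in $[0,1]$. We must show that $\mathcal E_Q(\phi)\ge1/R$. Recall that $\mathcal E_Q=(\mathcal E_P+\mathcal E_H)/2$.

If $\phi$ has no value in $(1/3,2/3)$, the promise gives $\mathcal E_P(\phi)\ge1/648$, and we are done. Otherwise, let $f=\min\{1,3\phi,3(1-\phi)\}$. This function attains $0$ and $1$, its support has at most $kK$ states, and $\mathcal E_Q(f)\le9\,\mathcal E_Q(\phi)$. If $\mathcal E_P(f)>\ell^{-2}$, we are again done.

In the remaining case, the conclusion of Lemma 3 holds with probability at least $1/2$. When it does, let $v$ be the start of the path, and let $y$ be a center with $f(y)\le1/4$ that is closest to $v$ in $F$. All centers closer to $v$ than $y$ lie in the support of $f$, so there are at most $k^2$ of them. Corollary 1 gives $\mathcal E_F^*(f)\ge1/(16g)$.

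On the other hand, given a nonempty $S$, the edge term of $\mathcal E^*_F(f)$ has expectation at most
$$\lambda\,\mathcal E_W(f)\le\lambda\,\mathcal E_{P_S}(f)\le\lambda\,\mathcal E_P(f),$$
by Fact 1. Therefore
$$\frac1{32g}\le\mathbb E\big[\mathcal E_F^*(f)\big]\le\lambda\,\mathcal E_P(f)+\ell\,\mathcal E_H(f)\le2\lambda\,\mathcal E_Q(f).$$
Thus $R=O(g\lambda)$ suffices. ∎

## 4 The Chain for General Graphs

We now establish the promise for the input graph and show how to maintain it. Let $X_0$ be the set of ports in the component to be explored.

**First Step.** Define a chain $P_0$ on $X_0$. From a port of $v$, it stays put with probability $1/2$. With probability $1/4$ it moves to a uniform port of $v$. With probability $1/4$ it moves to a uniform port of a uniform neighbor of $v$.

**Lemma 6.** $P_0$ is a lazy $(1,72)$-good chain.

**Proof.** Ports of adjacent vertices $u,v$ are joined with weight $1/(4\deg(u)\deg(v))$, so $P_0$ is symmetric. A cut that separates two ports of some vertex $v$ has weight at least $(\deg(v)-1)/(4\deg(v))\ge1/8$. Any other cut separates all ports of some vertex from all ports of a neighbor, and has weight at least $1/4$.

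A 1-gap of $f$ of length $w$ contains an open interval of length $w/2$ with no values of $f$. The cut at this interval gives $\mathcal E_{P_0}(f)\ge w^2/32$. ∎

**Second Step.** Given a lazy $(k^j,72)$-good chain $P_j$ on $X_j$, apply Section 3 with $K=k^j$. By Lemma 5, this yields a $(k^{j+1},R)$-good chain $Q_j$.

**Third Step.** Let $D=\lceil R\rceil$ and $X_{j+1}=X_j\times[D]$. From $(x,i)$, the chain $P_{j+1}$ stays put with probability $1/2$. With probability $1/4$ it replaces $i$ by a uniform index. With probability $1/4$ it moves $x$ according to $Q_j$.

The next lemma allows us to repeat the last two steps indefinitely.

**Lemma 7.** $P_{j+1}$ is a lazy $(k^{j+1},72)$-good chain.

**Proof.** Symmetry and laziness are immediate. Let $f$ have a $k^{j+1}$-gap, which we may take to be $(0,1)$.

Suppose that, for some $x$, two of the values $f(x,i)$ differ by at least $1/3$. Let $\bar f$ be the mean of $f(x,\cdot)$. The index moves at $x$ alone contribute energy
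$$\frac14\sum_i(f(x,i)-\bar f)^2\ge\frac14\cdot\frac1{18}=\frac1{72}.$$

Otherwise, each function $f(\cdot,i)$ has a value below $1/3$ and a value above $2/3$. Hence $(1/3,2/3)$ is a $k^{j+1}$-gap of each of them. The $Q_j$-moves then contribute at least $D/(36R)\ge1/36$. ∎

## 5 The Small-Space Algorithm

It remains to simulate these chains. A state of $X_j$ is stored as a port followed by $j$ indices. The sets $X_j$ themselves are never needed.

> **Algorithm 1: One step of $Q_j$**
>
> **Input:** a state $u\in X_j$. **Output:** a sample from $Q_j(u,\cdot)$.
>
> 1. With probability $1/2$, return one step of $P_j$ from $u$.
> 2. With probability $1-p$, return $u$. Otherwise draw a fresh $S$, conditioned on $u\in S$.
> 3. Choose $r\in\Pi$ uniformly. Choose $M\in\Pi$, where the value $M$ has probability $1/M$. With the remaining probability, return $u$.
> 4. Compute $\Gamma_r(u)$ by breadth-first search in $F$. As soon as this search finds more than $M$ centers, return $u$.
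> 5. Choose $i\in[M]$ uniformly. If $i>|\Gamma_r(u)|$, return $u$. Otherwise let $v$ be the $i$-th center of $\Gamma_r(u)$.
> 6. Compute $\Gamma_r(v)$ in the same $F$. As soon as this search finds more than $M$ centers, return $u$. If it finishes, return $v$.

**Storing the centers.** We encode states as elements of a binary field of size at least $1/p$, and store a random polynomial of degree at most $\ell$. A state is a center if the first $\log(1/p)$ bits of the polynomial's value at that state are zero. To condition on $u\in S$, we add the constant that cancels these bits at $u$ and leaves the other bits unchanged.

**Revealing the edges.** When a search first needs the neighbors of a center $a$, it *exposes* $a$. That is, it performs a Poisson($\lambda$) number of excursions from $a$, one after another, by recursive calls to $P_j$. For every endpoint $b\ne a$ that has not been exposed yet, it records the edge $\{a,b\}$. Adjacencies to previously exposed centers are read from the record. The record is erased when Algorithm 1 returns.

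**Theorem 1.** Let $k$ be a power of two with $k_0\le k\le\log n$. There is an exploration algorithm that uses $O(k^4\log^2n)$ bits and has expected running time
$$N^{1+O((\log k)^{-1/3})}\cdot(\log n)^{O(1)},$$
where the implied constants are absolute.

**Proof.** We first check that Algorithm 1 samples from $Q_j$. When $a$ is exposed, the numbers of excursions ending at the various centers $b$ are independent Poisson variables with means $\lambda W(a,b)$. Each pair is decided only when its first endpoint is exposed. Since $W$ is symmetric, the two searches see a graph with exactly the distribution of $F$. Steps 2–6 therefore move to $v\ne u$ with probability
$$p\cdot\mathbb E[h_F(u,v)\mid u\in S]=H(u,v),$$
as required.

We may assume that $k_0$ is large enough to ensure $D\le\sqrt k$. Let $J$ be the least integer with $(k/D)^J\ge16N$, and let $K=k^J$. Then
$$J\le1+\frac{2\log(16N)}{\log k}\qquad\text{and}\qquad K\le16Nk\,D^J .$$
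The exploration algorithm runs $P_J$ from $(x,1,\dots,1)$ for $O(K\log n)$ steps. It outputs the port of each state it visits. All these ports lie in the component of $x$.

For the second requirement of Definition 1, recall that $P_J$ is lazy and $(K,72)$-good. There are two cases.

- If $|X_J|\le K$, then $(\min f,\max f)$ is a $K$-gap of every nonconstant $f$. By Fact 1(2), all expected hitting times are at most $72K$. Each block of $144K$ steps thus visits any given port with probability at least $1/2$. By a union bound, $O(\log n)$ blocks visit all ports of the component with probability at least $1-n^{-10}$.
- If $|X_J|>K$, apply Lemma 1(3) to $O(\log n)$ consecutive blocks. With probability at least $1-n^{-10}$, the run visits at least $K/16$ distinct states. Each port belongs to $D^J$ states, so the run visits at least $K/(16D^J)\ge N$ distinct ports.

Next we bound the space. Since $D^J\le K\le n^{O(1)}$, states, field elements and counters take $O(\log n)$ bits each. At most one call per level is active at any time. It stores $O(k^2)$ states, their adjacency matrix, one polynomial and $O(1)$ counters. An excursion stores only its current state and its length. As there are $O(\log n)$ levels, the total is $O(k^4\log^2n)$ bits.

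Finally we bound the time. Given $M$, Algorithm 1 exposes at most $2M$ centers. Since $pT=O(\ell^2)$, its expected number of calls to $P_j$ is at most
$$1+p\sum_{M\in\Pi}\frac1M\cdot2M\cdot\lambda T=1+p\ell\lambda T=O(\ell^6).$$
This holds for every starting state. The bookkeeping per call or exposure takes polylogarithmic time.

Let $c_j$ be the maximum, over all starting states, of the expected time for one step of $P_j$. Whether a call is made is decided before the call begins, and given the past its expected cost is at most $c_j$. Hence
$$c_{j+1}\le O(\ell^6)\cdot\big(c_j+(\log n)^{O(1)}\big).$$
The total expected time is therefore
$$O(K\log n)\cdot c_J\le N\cdot\big(O(D\ell^6)\big)^J\cdot(\log n)^{O(1)}.$$
As $D\ell^6=2^{O(\log^{2/3}k)}$, the bound on $J$ gives the claim. ∎

**Corollary 2.** For every fixed $\epsilon>0$, undirected $s$–$t$ connectivity can be decided in time $O((n+m)^{1+\epsilon})$ and space $O(\log^2n)$. It can also be decided in time $(n+m)^{1+o(1)}$ and space $(\log n)^{2+o(1)}$. The algorithms never accept a disconnected pair, and they accept a connected pair with probability at least $2/3$.

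**Proof.** We may assume that $n$ is large, that $s\ne t$, and that neither vertex is isolated. Compute $m$ from the degrees, explore from a port of $s$ with $N=2m$, and accept if a port of $t$ appears. Stop after ten times the bound on the expected running time. For the first claim, take a sufficiently large constant $k=2^{O(1/\epsilon^3)}$. For the second, take $k=\Theta(\log\log n)$. ∎

**Corollary 3.** Within the same bounds, and with probability at least $2/3$, one can output exactly one vertex from each connected component. In particular, one can count the components and decide bipartiteness.

**Proof.** Isolated vertices are output directly. Let $\ell'=2\lceil5\log n\rceil$, and let $\Lambda$ be the least power of two that is at least $n^2$. Give the ports $(\ell'+1)$-wise independent uniform ranks $\eta(x)\in\{0,\dots,\Lambda-1\}$. This takes $O(\log^2n)$ bits. Order the ports by rank, breaking ties by name.

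For each port $x$ in turn, explore from $x$ with
$$N_x=\min\{2m,\ 1+\lceil8\ell'\Lambda/\eta(x)\rceil\},$$
where $N_x=2m$ if $\eta(x)=0$. Output the vertex of $x$ if no listed port precedes $x$.

The first port of each component always passes this test. Consider any other port $x$, and suppose that its exploration succeeds. If the list covers the component, then $x$ fails the test. Otherwise, the list contains at least $8\ell'\Lambda/\eta(x)$ other ports. Given $\eta(x)$, the list is independent of their ranks, and each has smaller rank with probability $\eta(x)/\Lambda$. By Fact 2, $x$ passes with probability at most $8n^{-10}$. A union bound over all ports proves correctness.

A harmonic sum gives $\mathbb E[N_x]=O(\log^2n)$. Since also $N_x\le2m$, Theorem 1 bounds the total expected time by $(n+m)^{1+O((\log k)^{-1/3})}(\log n)^{O(1)}$. We choose $k$ and cut off the computation as in Corollary 2.

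Finally, $G$ is bipartite if and only if its bipartite double cover has twice as many components as $G$. Each query to the double cover is answered by one query to $G$. ∎
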